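# Distortion of knots beyond bridge number and bridge distance

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The distortion of a rectifiable knot $\gamma\subset\mathbb R^3$ is $\delta(\gamma)=\sup_{x\ne y}d_\gamma(x,y)/|x-y|$. The distortion $\delta(K)$ of a tame knot type is the infimum over its rectifiable representatives. Write $b$, $d$ and $r$ for bridge number, bridge distance and representativity, and $T_{p,q}$ for a torus knot.

### Previous results

- Pardon [P] proved $\delta(K)\ge r(K)/160$. In particular, $\delta(T_{p,q})\ge\min(p,q)/160$.
- Blair, Campisi, Taylor and Tomova [BCTT] proved $\delta(K)\ge\min(d(K),2b(K))/160$.
- Gromov and Guth [GG] gave lower bounds in terms of hyperbolic volumes of branched covers.
- Vasudevan [V] proved $\delta(T_{p,p+1}\#K')\ge cp$ for every knot $K'$, with a universal constant $c>0$.

None of these bounds grows with $q$ for $T_{2,q}$. Whether $\delta(T_{2,q})\to\infty$ is listed as open in [V]. Studer [Stu] proved the upper bound $\delta(T_{2,q})=O(q/\log q)$.

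### New results

For a nontrivial knot $J$, let $e(J)$ be the least number of boundary components of a connected, incompressible, non-boundary-parallel planar surface with nonempty meridional boundary in the exterior of $J$. Put $e(J)=\infty$ if there is no such surface.

**Theorem A.** *Suppose that $K$ lies in a tubular neighbourhood of a nontrivial knot $J$, with winding number $n\ge1$. Then*
$$\delta(K)\ \ge\ \frac n{16}\,\min\bigl(e(J),\,2b(J)\bigr).$$
*In particular, this holds with $n=1$ for $K=J$ and for every connected sum $K=J\#K'$.*

**Corollary 1.** *Every nontrivial knot satisfies $\delta(K)\ge\frac1{16}\min(d(K),2b(K))$ and $\delta(K)\ge\frac1{16}r(K)$.*

Theorem A thus improves the main theorems of [BCTT] and [P] by a factor of ten. It also replaces $d$ by $e$, and extends the bound to connected sums and other satellites, where bridge distance gives no information.

The second theorem gives lower bounds that grow while the bridge number stays fixed.

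**Theorem B.** *There is a universal constant $c_0>0$ with the following property. Let $2\le p<q$ be coprime. If the group of $K$ surjects onto the group of $T_{p,q}$, taking a meridian to a meridian, then*
$$\delta(K)\ \ge\ c_0\,\frac{\log q}{\log\log q}.$$

**Corollary 2.** *For coprime $2\le p<q$ and every knot $K'$,*
$$\delta(T_{p,q}\#K')\ \ge\ \max\Bigl(\frac p8,\ c_0\frac{\log q}{\log\log q}\Bigr).$$
*In particular, $\delta(T_{2,q})\to\infty$, and only finitely many torus knots have distortion below any given bound.*

**Corollary 3.** *Among the alternating Johnson–Moriah knots of [BCTT, §4], distortion is unbounded even when both bridge number and bridge distance are fixed.*

We do not determine the growth rate of $\delta(T_{2,q})$. Nor do we decide whether large bridge distance alone forces large distortion.

### Sources of the methods

Theorem A follows Pardon's strategy of repeatedly cutting a box, with a more efficient choice of cuts. We choose a "big side" for each sphere, as in the bubble tangles of Lunel and de Mesmay [LM]. Consistency of this choice comes from a Casson–Gordon type argument [CG]. For $K=J$, a version with an unspecified constant is implicit in [LM] combined with [MPSS]. The constant and the satellite statement are the new parts of Theorem A.

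The earlier bounds use distortion to control the length of the knot inside a ball. Theorem B uses in addition that all strands meeting a ball lie on a single short arc of the knot. The algebraic tools are Stallings folds [Sta], Dirichlet's approximation theorem, and syllable-counting functions like Rolli's quasimorphisms [R].

## 2. Reduction to polygons

**Lemma 2.1.** *Let $M>\delta(\gamma)$ and $\Delta_0>0$. There are embedded polygons $K$, arbitrarily uniformly close to $\gamma$, with the following property.*

$(*)$ *If $\Delta\ge\Delta_0$ and $\operatorname{diam}Y\le\Delta$, then $K\cap Y$ lies in a subarc of $K$, possibly all of $K$, of length at most $2M\Delta$.*

*Proof.* Parametrize $\gamma$ by arclength and let $\eta>0$. A small generic perturbation of a fine inscribed polygon is embedded, and has a $(1+\eta)$-Lipschitz parametrization $\kappa$ with $|\kappa-\gamma|\le\eta$. If $\kappa(s),\kappa(t)\in Y$, then the parameter distance from $s$ to $t$ is at most $\delta(\gamma)(\Delta+2\eta)$. Fixing $s$ puts $K\cap Y$ in an arc of length at most $2(1+\eta)\delta(\gamma)(\Delta+2\eta)$. Take $\eta$ small. ∎

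## 3. Proof of Theorem A

We work in the PL category. Let $V\subset S^3$ be a solid torus with nontrivial core $J$, and let $E=\overline{S^3\setminus V}$. Let $K\subset\operatorname{int}V$ have winding number $n\ge1$. Then $\partial E$ is incompressible in $S^3\setminus K$, so the non-free group $\pi_1(E)$ injects into the group of $K$. Fix
$$0\le w<n\min(e(J),2b(J)).$$

All spheres are transverse to $K$, and their intersections with $K$ are called *punctures*. A sphere, or a ball that it bounds, is *admissible* if the sphere has at most $w$ punctures. The ball complementary to $B$ is denoted $B^*$. Isotopies are ambient and preserve $K$.

A *compressing disc* for a sphere $S$ is a disc $D\subset S^3\setminus K$ with $D\cap S=\partial D$, such that there are punctures on both sides of $\partial D$. An innermost circle argument gives the following standard fact.

**(I)** If some sphere in a finite disjoint family is compressible, then one of the spheres has a compressing disc whose interior misses the whole family.

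### 3.1. Big balls

**Lemma 3.1.** *The manifold $E$ can be isotoped off any finite disjoint union $\mathcal S$ of admissible incompressible spheres. It cannot be isotoped into both sides of one such sphere.*

*Proof.* Minimize the number of circles of $\mathcal S\cap\partial E$. Both surfaces are incompressible in the irreducible manifold $S^3\setminus K$. So these circles are essential in both, and the components of $\mathcal S\cap E$ are incompressible and not boundary parallel in $E$.

Suppose there is such a circle. One that is innermost on $\mathcal S$ bounds a disc on one side of $\partial E$. That side is $V$, because $J$ is nontrivial. Hence all the circles are meridians of $V$.

Let $F$ be a component of $\mathcal S\cap E$, with $k$ boundary circles. Each of the $k$ complementary discs of $F$ in its sphere has at least $n$ punctures, since its boundary has linking number $\pm n$ with $K$. Thus $k\le w/n<e(J)$, a contradiction.

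For the last assertion, an incompressible sphere splits the group of $K$ over a free group. If $\pi_1(E)$ were conjugate into both sides, it would fix an edge of the Bass–Serre tree, and so would be free. ∎

**Proposition 3.2.** *One can call exactly one side of each admissible sphere "big", invariantly under isotopy, so that:*

1. *If the sphere is incompressible, its big side is the side into which $E$ can be isotoped.*
2. *If a properly embedded disc missing $K$ cuts an admissible ball $B$ into $B_1$ and $B_2$, then $B$ is big if and only if $B_1$ or $B_2$ is big.*

*Proof.* Use (1) as the definition for incompressible spheres. A ball that misses $K$, or meets it in one unknotted arc, is then not big. Rule (2) is automatic for a disc that is not a compressing disc, since one piece misses $K$ and the other is isotopic to $B$.

We induct on the number $m$ of punctures. Assume that the choice has been made, and that (2) holds, for spheres with fewer than $m$ punctures.

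**Step 0. Two disjoint balls, each with fewer than $m$ punctures, are not both big.**

Take a counterexample $B,B'$ with the fewest punctures in total. By Lemma 3.1, one of the boundaries is compressible. By (I), we may assume that $\partial B$ has a compressing disc $D$ missing $B'$.

If $D\subset B$, it cuts off a big ball with fewer punctures. If $D\subset B^*$, it cuts $B^*$ into two balls that are not big. One of these contains $B'$. Its complement is big, misses $B'$, and has fewer punctures than $B$. Both cases contradict minimality.

Now let $S=\partial B$ be compressible, with $m\le w$ punctures. A compressing disc cuts its side of $S$ into two balls with fewer punctures. Say that the disc *votes* for its own side if one of these is big, and for the other side otherwise. It suffices to show that all compressing discs vote alike.

**Step 1. Discs on the same side vote alike.**

Two disjoint compressing discs in $B$ cut it into three balls. By induction, each disc votes for $B$ exactly when one of the three is big. By the usual outermost arc surgery, any two compressing discs in $B$ are joined by a sequence in which consecutive discs are disjoint.

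Suppose from now on that the discs in $B$ disagree with those in $B^*$. By Step 0, they cannot each vote for their own side. Hence *no ball cut off from $B$ or $B^*$ by a compressing disc is big.* We will derive a contradiction.

**Step 2. Compressing discs $D\subset B$ and $D'\subset B^*$ never have disjoint boundaries.**

Suppose they do. Let $D$ cut $B$ into $B_1,B_2$, with $\partial D'\subset\partial B_2$. Let $D'$ cut $B^*$ into $B_1',B_2'$, with $\partial D\subset\partial B_2'$.

The ball $B_2^*$ is big, and $D'$ cuts it into $B_1'$ and $B_1\cup B_2'$. Therefore $B_1\cup B_2'$ is big. By symmetry, so is $B_2\cup B_1'$. These are the two sides of one sphere with fewer than $m$ punctures, a contradiction.

Next, cut $B$ repeatedly along compressing discs until no piece contains a compressing disc for its own boundary. The cutting discs can be taken disjoint, with boundaries on $S$. Do the same for $B^*$. By (2), no piece is big. Shrink the pieces slightly, so that they miss one another and $S$. Let $\mathcal S$ be the union of their boundaries.

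**Step 3. The spheres of $\mathcal S$ are incompressible.**

Otherwise (I) gives a compressing disc $D$ with interior outside all the pieces. We may assume that $\partial D$ lies on a piece $B_1\subset B$.

Let $X$ be the union of the pieces in $B$ and the arcs dual to the cutting discs. Define $X'\subset B^*$ in the same way. The complement of $X\cup X'$ is a product $S\times(0,1)$ in which $K$ is vertical. Put $D$ in general position with respect to the arcs and the levels $S_t$.

Every regular level contains a circle of $D\cap S_t$ with punctures on both sides. Indeed, if not, we could replace subdiscs of $D$ by unpunctured discs of $S_t$, and $\partial D$ would be null-homotopic in $B\setminus K$. As $\pi_1(B_1\setminus K)$ is a free factor of $\pi_1(B\setminus K)$, Dehn's lemma would give a compressing disc inside $B_1$.

Among such circles, take one innermost on $D$. After removing the inessential circles inside it, it bounds a compressing disc on one side of $S_t$. Circles from the same level, or from two levels separated by a single critical point, can be isotoped to be disjoint in the punctured sphere. By Step 2, the side on which we obtain a disc is therefore independent of all choices and of $t$.

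Near $X$, the circles are meridians of the arcs of $X$, together with a copy of $\partial D$. All of them can be made disjoint from the boundary of a cutting disc in $B$. By Step 2, the side is $B$. Near $X'$, the circles are meridians of arcs of $X'$, so the side is $B^*$. This contradiction proves Step 3.

**Step 4. Conclusion.**

By Lemma 3.1, isotope $E$, and with it $V$, so that $E$ misses $\mathcal S$. Since no piece is big, all the pieces lie in $V$.

Inside each piece, replace $K$ by a trivial tangle joining the same pairs of endpoints. The result is a knot $L$ homotopic to $K$ in $V$, so its winding number is $n$. Both $(B,L\cap B)$ and $(B^*,L\cap B^*)$ are boundary sums of trivial tangles. Thus $S$ is a bridge sphere for $L$.

Schubert's theorem [Sch] says that a knot with wrapping number $k$ in a tubular neighbourhood of a nontrivial knot $J$ has bridge number at least $k\,b(J)$. Wrapping number is at least winding number, so
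$$m\ge2b(L)\ge2n\,b(J)>w.$$
This is the desired contradiction. ∎

**Lemma 3.3.** *An admissible ball $B$ disjoint from $E$ is not big.*

*Proof.* Induct on the number of punctures. If $\partial B$ is incompressible, use (1). Otherwise, as $\partial E$ is incompressible, there is a compressing disc for $\partial B$ missing $E$. If the disc lies in $B$, neither piece is big, by induction. If it lies in $B^*$, the piece containing $E$ is big, by induction applied to its complement. In both cases, apply (2). ∎

**Lemma 3.4.** *Let a properly embedded disc $D$, transverse to $K$, cut a big ball $B$ into $B_1$ and $B_2$. If $|\partial B\cap K|+2|D\cap K|\le w$, then $B_1$ or $B_2$ is big.*

*Proof.* Remove from $D$ a small unpunctured half-disc at its boundary. Thicken the rest to a product ball $U\subset B$ in which $K$ is vertical. The ball $U$ can be cut along discs missing $K$ into balls containing at most one arc, which is unknotted. So $U$ is not big.

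It meets $B^*$ in an unpunctured disc, and $B^*\cup U$ is admissible. By (2), $B^*\cup U$ is not big, so its complement is big. That complement consists of copies of $B_1$ and $B_2$ joined by a 1-handle missing $K$. Apply (2) again. ∎

### 3.2. Cutting boxes

**Lemma 3.5.** *Suppose that $K$ satisfies $(*)$, and let $M'>M$. There is $\tau>0$ such that every rectangular box $Q$ of diameter $\Delta\ge\Delta_0$ has a generic cut, parallel to a face, that meets $K$ in at most $2M'$ points and leaves two boxes of diameter at most $(1-\tau^3)^{1/2}\Delta$.*

*Proof.* Let $\ell_1,\ell_2,\ell_3$ be the side lengths, and let $v_i$ be the total variation of the $i$th coordinate on $K\cap Q$. Cauchy–Schwarz, applied to the unit tangent of $K$, gives
$$\sum_i\ell_iv_i\le\Delta\cdot\operatorname{length}(K\cap Q)\le2M\Delta^2.$$

The sides with $\ell_i\ge\tau\Delta$ satisfy $\sum\ell_i^2\ge(1-2\tau^2)\Delta^2$. Hence one of them has $v_i\le2M\ell_i/(1-2\tau^2)$.

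Consider cuts perpendicular to that side, at distance at least $\tau\ell_i$ from both ends. Their average number of punctures is at most
$$\frac{2M}{(1-2\tau)(1-2\tau^2)},$$
which is less than $2M'$ for small $\tau$. Each such cut lowers the squared diameter by at least $\tau\ell_i^2\ge\tau^3\Delta^2$. ∎

*Proof of Theorem A.* Suppose the theorem fails. Choose a representative $\gamma$ and numbers $\delta(\gamma)<M<M'$ with
$$w:=16M'<n\min(e(J),2b(J)).$$

Homeomorphisms of $S^3$ can be approximated by PL homeomorphisms [Mo]. So we may take the solid torus $V$, containing $\gamma$ in its interior with winding number $n$, to be PL. Choose $\Delta_0<\frac12\operatorname{dist}(\gamma,E)$. Take a polygon $K$ from Lemma 2.1 within $\Delta_0$ of $\gamma$. It also has winding number $n$ in $V$.

A cube containing $K$ in its interior is big, because its complement misses $K$. Suppose we have a big box $Q$ of diameter at least $\Delta_0$, each of whose six faces has at most $2M'$ punctures. Cut it by the rectangle $D$ of Lemma 3.5. Then
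$$|\partial Q\cap K|+2|D\cap K|\le 6\cdot2M'+2\cdot2M'=w.$$
By Lemma 3.4, one of the two new boxes is big. Each of its faces is $D$ or part of a face of $Q$, and so again has at most $2M'$ punctures.

After finitely many steps we reach a big box of diameter less than $\Delta_0$. It misses $K$ or misses $E$. By Proposition 3.2(1) or Lemma 3.3 it is not big, a contradiction. ∎

## 4. Subgroups of $\mathbb Z/p*\mathbb Z/q$ generated by meridians

The group of $T_{p,q}$ is $\langle u,v\mid u^p=v^q\rangle$, with meridian $u^iv^j$ where $qi+pj=1$. Killing $u^p$, and putting $a=u^i$ and $c=v^j$, gives the quotient
$$\Lambda=\langle a\mid a^p\rangle*\langle c\mid c^q\rangle,$$
in which the meridian is $\mu=ac$.

The goal of this section is Lemma 4.4, a criterion for conjugates of $\mu$ to generate a free group.

### 4.1. Functions that are additive on prescribed products

Let $R\subset\mathbb Z/q$. A function $\psi:\mathbb Z/q\to\mathbb R$ is *$R$-adapted* if it is odd, $\psi(1)=1$, and
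$$\psi(s\pm t)=\psi(s)\pm\psi(t)\qquad(s,t\in R).$$

**Lemma 4.1.** *If $q>4^{|R|+1}$, then an $R$-adapted function exists.*

*Proof.* By the pigeonhole principle, there is $k\not\equiv0\pmod q$ such that $ks/q$ is at distance less than $1/4$ from an integer for every $s\in R\cup\{1\}$. Let $\langle x\rangle$ be the representative of $x$ modulo $1$ in $(-\frac12,\frac12)$, with value $0$ at half-integers. Put $\psi(s)=\langle ks/q\rangle/\langle k/q\rangle$. ∎

Given $\psi$, assign weight $-i$ to a syllable $a^i$ and weight $\psi(j)$ to a syllable $c^j$. Weights are taken in $\mathbb R/p\mathbb Z$. Define
$$\varphi:\Lambda\to\mathbb R/p\mathbb Z$$
by summing the weights in the normal form. Then $\varphi(g^{-1})=-\varphi(g)$ and $\varphi(\mu)=0$.

Say that a statement about $\varphi$ *holds at cost $N$* if there is a set $R$, with $|R|\le N$, such that the statement holds for every $R$-adapted $\psi$. Costs add when statements are combined.

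**(II)** For given $g,h\in\Lambda$, the identity $\varphi(gh)=\varphi(g)+\varphi(h)$ holds at cost $2$.

To see this, multiply the normal forms. Some pairs of inverse syllables cancel, and then at most one pair merges. If the merging pair is $c^s,c^t$, take $R=\{s,t\}$. Otherwise no condition is needed.

In particular, for given $g$, the identity $\varphi(g\mu^{\pm1}g^{-1})=0$ holds at cost $4$.

### 4.2. Labelled graphs

A *$\Lambda$-graph* is a connected bipartite graph, with $a$-vertices and $c$-vertices, in which each edge $f$ has a *position* $\alpha(f)\in\mathbb Z/p$ at its $a$-end and a position $\beta(f)\in\mathbb Z/q$ at its $c$-end. We may freely add a constant to all the positions at one vertex.

Paths begin and end at midpoints of edges. Passing from $f$ to $f'$ through an $a$-vertex reads the syllable $a^{\alpha(f')-\alpha(f)}$. Passing through a $c$-vertex reads $c^{\beta(f')-\beta(f)}$.

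For a path $\sigma$, let $\lambda(\sigma)\in\Lambda$ be the product of the syllables read. It depends only on the homotopy class of $\sigma$. Let $\omega(\sigma)$ be the sum of their weights. Call $\sigma$ *normal* if the word it reads is in normal form. In that case $\omega(\sigma)=\varphi(\lambda(\sigma))$.

A *bigon* is an ordered pair $(f,f')$ of edges with the same endpoints such that
$$\alpha(f')=\alpha(f)+1,\qquad \beta(f)=\beta(f')+1.$$
The loop around it reads $\mu$ and has weight $0$. Both short paths from its first edge $f$ to its second edge $f'$ have weight $-1$.

**Lemma 4.2.** *Let $\Gamma$ be a finite $\Lambda$-graph of rank at most $m$, with at most two vertices of valence one. At cost $6m$, the weight of a path in $\Gamma$ depends only on its homotopy class.*

*Proof.* By Euler characteristic, the sum of $\operatorname{val}-2$ over vertices of valence at least three is at most $2m$. So the sum of their valences is at most $6m$. Let $R$ consist of all positions at such $c$-vertices.

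At each vertex, the weight of passing from $f$ to $f'$ now has the form $t(f')-t(f)$, for some function $t$ on the incident edges. For $a$-vertices this is immediate. For $c$-vertices of valence at most two it follows from oddness of $\psi$. For the remaining vertices it follows from adaptedness. Thus backtracking does not affect the weight. ∎

**Lemma 4.3.** *Let $H\le\Lambda$ be torsion-free. Suppose that $H$ is the normal closure in $H$ of elements $x_1,\dots,x_m$, each conjugate to $\mu$ in $\Lambda$. Then:*

1. *$H$ is generated by $h_1x_1h_1^{-1},\dots,h_mx_mh_m^{-1}$ for suitable $h_i\in H$.*
2. *At cost $6m$, the function $\varphi$ vanishes on all of $H$.*

*Proof.* Let $\Gamma$ be the quotient of the Bass–Serre tree of $\Lambda$ by $H$. Its edges are the cosets $Hg$. Since $H$ is torsion-free, it acts freely. So right multiplication by $a$ and $c$ defines positions, and $\lambda$ identifies $\pi_1(\Gamma)$, based at the edge $H$, with $H$. Each $x_i=g_i\mu g_i^{-1}$ determines a bigon $(Hg_i,Hg_ia)$.

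Attaching discs to these $m$ bigons gives a simply connected complex. Choose one edge from each class of the equivalence relation generated by the bigons. The complex retracts onto the subgraph of chosen edges, which is therefore a spanning tree. The $m$ bigon loops, based using this tree, generate $\pi_1(\Gamma)$. This proves (1).

Every element of $H$ is read by a normal loop at the base edge. The base edge and these loops form the finite based core of $\Gamma$. It has rank at most $m$, and only the ends of the base edge can have valence one. By Lemma 4.2, at cost $6m$ the weight is a homomorphism on its fundamental group. It vanishes on the bigon loops, and hence vanishes identically. ∎

**Lemma 4.4.** *Suppose that $\varphi(g_1)=\dots=\varphi(g_m)$ holds at cost $N$, and that $q>4^{N+6m+1}$. Then the group*
$$H=\langle g_1\mu g_1^{-1},\dots,g_m\mu g_m^{-1}\rangle$$
*is free.*

*Proof.* We may assume that the $g_i$ are distinct. Start with a base edge $f_0$. For each $i$, attach a normal path starting at $f_0$ and reading $g_i$, so that the result is a tree. Double the last edge of each path, making it the first edge of a bigon. The resulting $\Lambda$-graph $\Gamma$ has the following properties.

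- (a) It is a tree in which at most $m$ edges have been doubled into bigons.
- (b) For each $i$, there is a normal path $\sigma_i$ reading $g_i$ from $f_0$ to the first edge of a bigon. Every bigon occurs in this way, and these paths and the bigons cover $\Gamma$.
- (c) $\lambda(\pi_1(\Gamma,f_0))=H$.

We fold $\Gamma$ while preserving these properties. Suppose that distinct edges $f,f'$ have the same position at a common vertex. They do not form a bigon, so by (a) their other endpoints are distinct.

*Claim. If both edges belong to bigons, then both are first edges or both are second edges.*

By (b), an edge that is not $f_0$ and is not in a bigon is an interior edge of a normal path. Thus only the ends of $f_0$ can have valence one. By Lemmas 4.1 and 4.2, we can choose $\psi$ so that $\omega$ is homotopy invariant on the current graph and all $\varphi(g_i)$ have a common value $\theta$.

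By (a), every loop then has weight zero. So the weight of a path from $f_0$ to an edge depends only on that edge. By (b), it is $\theta$ for the first edge of each bigon and $\theta-1$ for the second. It is the same for $f$ and $f'$, since passing between them reads a trivial syllable. As $1\ne0$ in $\mathbb R/p\mathbb Z$, the claim follows.

Now identify $f$ with $f'$ and identify their other endpoints, first shifting positions so that they agree there. If both edges belong to bigons, the claim shows that their partner edges now have the same endpoints and the same positions. Identify these as well.

This operation folds two edges of the underlying tree. It preserves the words read along paths and is surjective on fundamental groups. Hence it preserves (a)–(c). It also lowers the number of edges. The function $\psi$ is chosen afresh at each step, and is used only to prove the claim.

Eventually the edges at each vertex have distinct positions. Then every non-backtracking loop is normal, so $\lambda$ is injective on the free group $\pi_1(\Gamma,f_0)$. By (c), $H$ is free. ∎

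## 5. Proof of Theorem B

Let $\gamma$ be a representative of finite distortion, and put $M=2\delta(\gamma)\ge2$. Its group surjects onto $\Lambda$, with a meridian mapping to $\mu$. We will prove
$$\log q=O(M\log M),\tag{5.1}$$
which implies the theorem. All implicit constants are universal.

The plan is to find a ball, at nearly the smallest possible scale, whose image in $\Lambda$ contains torsion. That image is generated by meridians lying along one short arc. If (5.1) failed, Lemma 4.4 would make it free.

### Step 1. The critical scale

Let $U$ be a tubular neighbourhood of $\gamma$, and choose $r_0>0$ so that its interior contains the $3r_0$-neighbourhood of $\gamma$. Take a polygon $K$ within $r_0$ of $\gamma$ satisfying $(*)$ with $\Delta_0=r_0/2$.

The polygon has winding number one in $U$, so $H_1(\partial U)\to H_1(U\setminus K)$ is an isomorphism. Abelianization therefore retracts $\pi_1(U\setminus K)$ onto $\pi_1(\partial U)$. By van Kampen's theorem, the group of $K$ surjects onto that of $\gamma$, preserving the meridian. We obtain a surjection
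$$\rho:\pi_1(\mathbb R^3\setminus K)\to\Lambda.$$
Orient $K$ so that positive meridians map to conjugates of $\mu$.

Call a ball or cube $Y$ *good* if the image of $\pi_1(Y\setminus K)$ is torsion-free, and *bad* otherwise. Goodness passes to smaller balls and cubes. Since $Y$ is simply connected, $\pi_1(Y\setminus K)$ is normally generated by meridians.

Every open ball of radius $r_0$ either misses $K$ or lies in $U$. Its image is then trivial or conjugate to $\langle\mu\rangle$, so it is good. A ball containing $K$ is bad. Hence
$$\varepsilon=\sup\{t:\text{every open ball of radius }t\text{ is good}\}$$
lies in $[r_0,\infty)$. Rescale so that $\varepsilon=2$. Then every closed unit cube is good, some ball $B_0$ of radius $4$ is bad, and $(*)$ holds for all $\Delta\ge1$.

Let $B_1$ be the concentric ball of radius $10$. By $(*)$, the nonempty set $K\cap B_1$ lies in an arc $A\subset K$ of length at most $40M$. If $A=K$, cut it open at a point. Put $Z=A\cup B_1$.

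Every point of $Z$ is within distance $20$ of $A$. Applying $(*)$ to pairs of points, we find that for $t\ge1$,
$$\operatorname{length}\{y\in K:\operatorname{dist}(y,Z)\le t\}\le40M+4M(t+20)=O(Mt).\tag{5.2}$$

### Step 2. A subdivision with few punctures

Choose $k$ with $\operatorname{diam}Z<2^k=O(M)$. Translate the standard dyadic grid by a uniformly random vector in $[0,2^k)^3$. Start with a $2\times2\times2$ block of cubes of side $2^k$ containing $Z$ in its interior. Repeatedly subdivide into eight any cube that meets $Z$ and has side greater than $1$.

Call the final cubes *leaves*. Every leaf meeting $Z$ is a unit cube. Let $X$ be the union of the boundaries of the leaves.

A cube of side $2^j$ in this construction lies within distance $2^{j+2}$ of $Z$. The set $Z$ can be covered by $O(1+M2^{-j})$ balls of radius $2^j$. Summing over $j$, there are $O(M)$ leaves.

By (5.2), the part of $K$ within distance $2^{j+2}$ of $Z$ has length $O(M2^j)$. It therefore meets the grid planes of spacing $2^j$ in $O(M)$ points on average. Summing over $0\le j\le k$, we can fix a generic translation for which
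$$|K\cap X|=O(M\log M).\tag{5.3}$$

The space $X$ is simply connected, since it is a deformation retract of the initial block with one interior point removed from each leaf. Give $X$ the cell structure whose vertices are the corners of leaves and whose 2-cells are the inclusion-minimal faces of leaves. There are $O(M)$ cells, each edge lies in at most four 2-cells, and the 1-skeleton misses $K$.

Fix a path in the knot complement from the base point to each vertex. Every path $\sigma$ between vertices that misses $K$ then has a value $\rho(\sigma)\in\Lambda$, and these values multiply under concatenation.

### Step 3. Making $\varphi$ vanish on loops

An *elementary path* is either an edge of $X$, or a path in $Q\setminus K$ between two corners of a unit leaf $Q$. There is no restriction on its length.

**Claim.** *Given loops made of $t$ elementary paths in total, $\varphi\circ\rho$ vanishes on all of them at cost $O(t+M\log M)$.*

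Consider a 2-cell with oriented boundary edges $f_1,\dots,f_s$ and $l$ punctures. The product $\rho(f_1)\cdots\rho(f_s)$ is a product of $l$ conjugates of $\mu^{\pm1}$. By (II),
$$\sum_i\varphi(\rho(f_i))=0$$
at cost $O(s+l)$. So at total cost $O(M\log M)$, the function $f\mapsto\varphi(\rho(f))$ is a 1-cocycle on $X$. As $X$ is simply connected, there is a function $\theta$ on the vertices such that every edge $\sigma$ satisfies
$$\varphi(\rho(\sigma))=\theta(\text{end of }\sigma)-\theta(\text{start of }\sigma).\tag{5.4}$$

For each unit leaf $Q$, choose a corner, and let $H_Q$ be the image of $\pi_1(Q\setminus K)$ based there. It is torsion-free, and is normally generated by one meridian for each arc of $K\cap Q$. By (5.3), there are $O(M\log M)$ such arcs in total. By Lemma 4.3(2), $\varphi$ vanishes on all the groups $H_Q$ at total cost $O(M\log M)$.

An elementary path in $Q$ is homotopic to at most three edges, followed by a loop in $Q\setminus K$ at the chosen corner, followed by at most three edges. By (II), it satisfies (5.4) at additional cost $O(1)$. Apply (II) along each given loop. The terms in (5.4) telescope, which proves the claim.

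### Step 4. The bad ball

Choose a $9\times9\times9$ block $P$ of unit grid cubes with $B_0\subset P\subset B_1$. Its cubes are leaves. Fix a vertex $o$ of $P$, and let $H$ be the image of $\pi_1(P\setminus K,o)$. Since $B_0$ is bad, $H$ has torsion.

Add the cubes of $P$ in lexicographic order. Each new cube meets the union of the earlier ones in a disc, which stays connected when its punctures are removed. By van Kampen's theorem, $H$ is generated by the groups $H_Q$, for $Q\subset P$, transported to $o$ along edge paths of bounded length.

By Lemma 4.3(1), $H$ therefore has generators
$$x_i=\rho(\sigma_i\,\nu_i\,\sigma_i^{-1}),\qquad 1\le i\le m,\qquad m=O(M\log M).$$
Here $\nu_i$ is a small positive meridian about a point $y_i\in K$ in the interior of a cube $Q_i\subset P$. The path $\sigma_i$ is an edge path of bounded length from $o$, followed by a path in $Q_i\setminus K$.

All the points $y_i$ lie on $A$. Number them in order along $A$. Take a parallel copy $A'$ of $A$ passing through the base points of the $\nu_i$. Choose it, and the meridians, so close to $A$ that $A'$ stays in the unit leaves and crosses $X$ only $O(M\log M)$ times.

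Let $A_i'$ be the part of $A'$ from $\nu_i$ to $\nu_{i+1}$. Sliding a meridian along $A$ gives
$$x_i=v_ix_{i+1}v_i^{-1},\qquad v_i=\rho(\sigma_iA_i'\sigma_{i+1}^{-1}).$$

Whenever $A'$ crosses a face, insert a detour in that face to a corner and back, avoiding $K$. The loops defining the $v_i$ then consist of $O(M\log M)$ elementary paths in total. By Step 3, all $\varphi(v_i)$ vanish at cost $O(M\log M)$.

Choose $g_1$ with $x_1=g_1\mu g_1^{-1}$, and put $g_{i+1}=v_i^{-1}g_i$. Then $x_i=g_i\mu g_i^{-1}$ for every $i$. By (II),
$$\varphi(g_1)=\dots=\varphi(g_m)$$
holds at cost $N=O(M\log M)$. Since $H$ has torsion, Lemma 4.4 forces $q\le4^{N+6m+1}$. This is (5.1), and Theorem B follows. ∎

## 6. Proofs of the corollaries

**Corollary 1.** Apply Theorem A with $K=J$. For a prime knot with $b(K)\ge3$, an essential meridional planar surface $F$ gives $d(K)\le2-\chi(F)$. This is Tomova's version [To, §5] of a theorem of Bachman and Schleimer [BS]. Thus $d(K)\le e(K)$.

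Composite knots have $d(K)\le3$ [To], and knots with $b(K)\le2$ have $2b(K)\le4$. In these cases the first inequality already follows from $\delta(K)\ge1$.

The second inequality follows from Ozawa's bounds $r(K)\le b(K)$ and $r(K)\le e(K)$ [O]. ∎

**Corollary 2.** We have $b(T_{p,q})=p$ [Sch]. The only essential surfaces with boundary in a torus knot exterior are the Seifert surface and the cabling annulus, among connected orientable surfaces [Ts]. So $e(T_{p,q})=\infty$, and Theorem A gives the bound $p/8$.

Abelianizing the group of $K'$ gives a meridian-preserving surjection from the group of $T_{p,q}\#K'$ onto that of $T_{p,q}$. Theorem B gives the other bound. ∎

**Corollary 3.** The knots in [BCTT, §4] are alternating $2b$-plats. Each twist box has at least three crossings. The number is odd in the last row and even elsewhere. By the theorem of Johnson and Moriah [JM] quoted there, bridge number and bridge distance depend only on the numbers of strands and rows. Fix these numbers.

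For odd $q\ge3$, give each box between the second and third strands $q$ crossings if it is in the last row, and $2q$ crossings otherwise. Above the last row, the second and third strands are both oriented opposite to the first. They are therefore parallel in all these boxes.

Let $x,y$ be the two standard meridians of the closed 2-braid $T_{2,q}$. Between the rows of the plat, label the first two strands $x$ and all the others $y$. Every box between the second and third strands preserves the labels $(x,y)$, because its number of crossings is a multiple of $q$. All other boxes, and all caps, involve equal labels.

The labels thus define a meridian-preserving surjection onto the group of $T_{2,q}$. Apply Theorem B and let $q\to\infty$. ∎
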